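\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SAT}{\mathrm{3SAT}}
\newcommand{\GapSVP}{\mathrm{GapSVP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\bH}{\mathbf H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\title{Near-Exponential Hardness for Euclidean SVP\\ via a Linear-Size Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
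\maketitle

\begin{abstract}
We give a randomized polynomial-time reduction from gap $\SAT$ with $m$ clauses to the Euclidean shortest vector problem in rank $O(m)$, with a constant approximation factor greater than one. The same lattice works in every $\ell_p$ norm with $1\le p<\infty$. Together with quasilinear PCPs, this reduces $\SAT$ itself to SVP in rank $m(\log m)^{O(1)}$. Hence SVP in rank $M$ has no $2^{M^{1-\eps}}$-time algorithm for any $\eps>0$, unless $\SAT$ has a randomized $2^{m^{1-\eps'}}$-time algorithm for some $\eps'>0$. The exponent of $M$ is optimal. For $p\le2$, a linear-size reduction was previously known only under the conjecture that lattices with exponential kissing number exist.

Our reduction does not use a locally dense lattice. We build an algebraic geometry code in which a satisfying assignment gives a set of blocks supporting a subcode of unusually large dimension. Encoding each block as a syndrome of a Hadamard code turns this excess dimension into an exponential excess of short lattice vectors. Passing to a random sublattice gives the gap in vector length.
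\end{abstract}

\section{Introduction}\label{sec:intro}

A lattice of rank $M$ is the set $\Lambda$ of integer combinations of $M$ linearly independent vectors. We write $\lambda_1^{(p)}(\Lambda)$ for the least $\ell_p$ norm of a nonzero vector of $\Lambda$. The shortest vector problem (SVP) asks for such a vector, and has the following decision version.

\begin{problem}[$\gamma$-$\GapSVP_p$]
Given a basis of a lattice $\Lambda$ and a rational $r>0$, decide which of the following holds, under the promise that one does.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\lambda_1^{(p)}(\Lambda)\le r$.
\item $\lambda_1^{(p)}(\Lambda)>\gamma r$.
\end{enumerate}
\end{problem}

Euclidean SVP can be solved in time $2^{O(M)}$~\cite{AKS,ADRS}, and Hhan~\cite{Hhan} recently obtained time $2^{M/2+o(M)}$. The parameters of lattice cryptosystems are chosen on the premise that exponential time is needed. NP-hardness does not support this premise, since it is consistent with an algorithm running in time $2^{M^{0.6}}$. To exclude such an algorithm, we need a reduction whose output rank is close to the size of its input.

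\paragraph{A Brief History of SVP Hardness.}
Ajtai~\cite{Ajtai} proved Euclidean SVP NP-hard under randomized reductions. Micciancio~\cite{Mic} obtained a constant approximation factor and Khot~\cite{Khot} obtained every constant factor. Wan~\cite{Wan1,Wan2} proved these results with deterministic reductions. Building on OpenAI's reduction to the closest vector problem~\cite[Chapter~7]{OpenAI}, Hair and Sahai~\cite{HS1} obtained a polynomial factor for every $p>2$. They then reached the factor $M^{1/2-\eps}$ for $p=2$~\cite{HS2}, which settles the exponent of the approximation factor. All of these reductions increase the instance size polynomially.

The study of running time began with Bennett, Golovnev and Stephens-Davidowitz~\cite{BGS}, who treated the closest vector problem and $\mathrm{SVP}_\infty$. Aggarwal and Stephens-Davidowitz~\cite{AS} gave a linear-size reduction from gap $\SAT$ to $\mathrm{SVP}_p$ for every $p>2$. Aggarwal, Gupta, Morolia and Zhang~\cite{AGMZ} did the same starting from exact $\SAT$, and listed the range $1\le p\le2$ as an open problem.

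Both of these reductions use a \emph{locally dense lattice}, in which exponentially more vectors are close to some target than are close to the origin. For $p>2$ the lattice $\Z^M$ has this property. For $p=2$, Aggarwal and Stephens-Davidowitz showed that lattices with exponential kissing number would suffice. Vl\u{a}du\c{t}~\cite{Vladut} announced such lattices, but Bennett, Golovnev and Regev~\cite{BGR} found an error in the construction. The best published lower bounds are $2^{M^{1/2+o(1)}}$~\cite{LK,BHLS}, and come from Reed--Solomon lattices~\cite{BP}. As far as we know, no earlier reduction from $\SAT$ rules out time $2^{M^c}$ for Euclidean SVP for any $c>1/2$.

\paragraph{Our Result.}
We give a linear-size reduction for all finite norms at once, with no geometric conjecture. Call a formula with $m$ clauses \emph{$\delta$-unsatisfiable} if every assignment violates at least $\delta m$ clauses.

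\begin{theorem}[Main Theorem]\label{thm:main}
For every $\delta>0$ there are constants $\eta>0$ and $C$, and a randomized polynomial-time algorithm, with the following property. The algorithm maps a $3$CNF formula $\varphi$ with $m$ clauses to an integer $R\ge1$ and a basis of a lattice $\Lambda\subseteq\Z^M$ of rank $M\le Cm$. With probability at least $9/10$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\varphi$ is satisfiable, then $\Lambda$ contains a vector in $\{0,\pm1\}^M$ with exactly $R$ nonzero entries.
\item If $\varphi$ is $\delta$-unsatisfiable, then every nonzero $\bx\in\Lambda$ has $\|\bx\|_1>(1+\eta)R$.
\end{enumerate}
\end{theorem}

An integer vector satisfies $\|\bx\|_p^p\ge\|\bx\|_1$, with equality on $\{0,\pm1\}^M$. The theorem therefore gives a gap of $(1+\eta)^{1/p}$ in every finite $\ell_p$ norm.

\begin{corollary}[Near-Exponential Hardness]\label{cor:main}
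For every rational $p\ge1$, and in particular for $p=2$, there is a constant $\gamma>1$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a randomized polynomial-time reduction from $\SAT$ with $m$ clauses to $\gamma$-$\GapSVP_p$ in rank $m(\log m)^{O(1)}$.
\item Suppose that there is no $\eps>0$ for which $\SAT$ has a randomized $2^{O(m^{1-\eps})}$-time algorithm. Then there is no $\eps>0$ for which $\gamma$-$\GapSVP_p$ has a randomized algorithm running in time $2^{O(M^{1-\eps})}$ times a polynomial in the input length.
\end{enumerate}
\end{corollary}

The papers~\cite{BGS,AS,AGMZ} state their results under the Exponential Time Hypothesis (ETH) or its gap version. In that language, Theorem~\ref{thm:main} says that randomized Gap-ETH implies a $2^{\Omega(M)}$ lower bound for Euclidean SVP. Refutations of ETH have recently been announced (see~\cite{SH} and the discussion in~\cite{HS2}), so we make no use of either hypothesis. Theorem~\ref{thm:main} and Corollary~\ref{cor:main}(i) are unconditional. Part~(ii) assumes only a randomized form of the weaker hypothesis whose consequences are studied in~\cite{SH}.

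Our result has three limitations. The reduction is randomized. The factor $\gamma$ is a small constant, so the result is incomparable with~\cite{HS2}. Finally, starting from exact $\SAT$ costs the polylogarithmic overhead of a PCP.

\paragraph{From Close Vectors to Large Subcodes.}
In~\cite{HS1}, a satisfying assignment gives a single short vector. The competing vectors concentrate their entries in a few blocks, and the $\ell_p$ norm penalizes this only when $p>2$. In our reduction a satisfying assignment gives a whole linear space of codewords with a common support. We do not try to make the competing vectors long. We count them, and show that the space coming from a satisfying assignment produces exponentially more lattice vectors of the same length. The main step is to prove that the generalized Hamming weights~\cite{Wei} of a linear code are hard to approximate, with a linear gap in both support size and dimension (Theorem~\ref{thm:code}).

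Several ingredients come from earlier work. Anchor points, with one coordinate for each possible value of an assignment function, come from~\cite{OpenAI,HS1}. Finding many functions with only rational zeros by the pigeonhole principle on divisor classes goes back to Rosenbloom and Tsfasman~\cite{RT} and Ashikhmin, Barg and Vl\u{a}du\c{t}~\cite{ABV}. Our space of functions is modeled on the key equation of algebraic decoding~\cite{Pel}. Reading an assignment from a dense family through a random map is in the spirit of~\cite{Ajtai,Mic,DMS}. The final random sublattice is Khot's sparsification~\cite{Khot}, used as in~\cite{AS}.

\section{Preliminaries}\label{sec:prelim}

Write $[N]=\{1,\ldots,N\}$. Vectors are row vectors. A \emph{block code} is a linear subspace $\cC\le(\F_2^a)^N$. For $S\subseteq[N]$, the \emph{shortened subcode} $\cC_S$ consists of the codewords whose blocks outside $S$ are zero.

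\begin{theorem}[Gap Formulas]\label{thm:pcp}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(\cite{Dinur}, building on~\cite{BSS})} For an absolute constant $\delta>0$, a polynomial-time algorithm maps a $3$CNF formula with $m$ clauses to one with $m(\log m)^{O(1)}$ clauses. The output is satisfiable if the input is, and is $\delta$-unsatisfiable otherwise.
\item \textup{(\cite{PY})} For every $\delta>0$ there are constants $\delta'>0$ and $B$, and a polynomial-time algorithm mapping a $3$CNF formula with $m$ clauses to one with $O(m)$ clauses in which each variable occurs in at most $B$ clauses. It preserves satisfiability, and maps $\delta$-unsatisfiable formulas to $\delta'$-unsatisfiable ones.
\end{enumerate}
\end{theorem}

Let $F$ be a function field of genus $g$ with constant field $\F_q$. For a divisor $E$, write
\[
 L(E)=\{f\in F^\times:\operatorname{div}(f)+E\ge0\}\cup\{0\}.
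\]
We identify a set of rational places with the divisor given by their sum. We use the following standard facts~\cite{Sti}.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item If $\deg E<0$ then $L(E)=0$. If $\deg E\ge2g-1$ then $\dim L(E)=\deg E+1-g$.
\item If $E$ is effective, a nonzero $f\in L(E)$ has at most $\deg E$ zeros.
\item There are at most $(\sqrt q+1)^{2g}$ linear equivalence classes of divisors of any given degree.
\end{enumerate}
We also use that $L(E)\cap L(E')=L(\min(E,E'))$, where the minimum is taken place by place.

\begin{theorem}[The Garcia--Stichtenoth Tower]\label{thm:tower}
Fix a prime power $\ell$ and let $q=\ell^2$. For every $s=\ell^i$ with $i\ge1$, there is a function field with constant field $\F_q$, genus at most $s$, and at least $(\ell-1)s+1$ rational places~\cite{GS}. In time polynomial in $s$, one can list this many rational places, compute a basis of $L(E)$ for any divisor $E$ supported on them with coefficients of size $O(s)$, and evaluate the basis functions at the listed places where they are regular~\cite{SAKSD,Hess}.
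\end{theorem}

\section{Technical Overview}\label{sec:overview}

This section is informal. The proofs begin in Section~\ref{sec:code}.

\subsection{From Subcodes to the Shortest Vector}

Suppose we can build a lattice that has exponentially more vectors of length at most $r$ in the YES case than it has vectors of length at most $\gamma r$ in the NO case. A random sublattice of suitable index then keeps a short vector in the first case and none in the second. So it suffices to create a gap in the \emph{number} of short vectors.

Start with a block code $\cC$. Replace each block by a vector in $\Z^D$, for a large constant $D$, and require that the syndromes of these vectors form a codeword. We choose the syndrome map so that the nonzero vectors of each $\ell_1$ norm are exactly equidistributed among the syndromes. The resulting lattice $\Lambda_0$ then satisfies
\begin{equation}\label{eq:overview}
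 \sum_{\bx\in\Lambda_0}t^{\|\bx\|_1}=\sum_{S\subseteq[N]}|\cC_S|\,\Phi(t)^{|S|},
\end{equation}
where $\Phi(t)$ is the contribution of one nonzero block. We also pad the syndromes with zeros, which charges a large fixed cost for each nonzero block. Vectors of a given length prefer to spread over many blocks, and the fixed cost pushes the other way. The two effects balance at a number $k$ of nonzero blocks that we control through the length. The count of short vectors is then governed by the largest $|\cC_S|$ with $|S|\approx k$.

We therefore want a code for which some set of $k$ blocks supports a subcode of dimension $d$ in the YES case, while no set of $k+\eps N$ blocks supports dimension more than $d-\eps N$ in the NO case.

\subsection{Encoding a Satisfying Assignment}

It is convenient to consider the complement of $S$. We have a vector space $W$ and a list of linear tests, and we must select a prescribed number of tests so that the subspace passing all of them is large.

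We describe the construction using polynomials. For a set $Z\subseteq\F_q$ of size $b$, let $F_Z$ be the monic polynomial with root set $Z$. Fix one such set $Z_0$, and let
\[
 W=\{u=F_{Z_0}v+w:\ \deg v\le G,\ \deg w\le b-G\}.
\]
There is a \emph{point test} $u(P)=0$ for each point $P$ in a fixed set. Suppose $F_Z$ has the same top $2G$ coefficients as $F_{Z_0}$. Then every multiple $F_Zv$ with $\deg v\le G$ lies in $W$, so the $b$ point tests in $Z$ are passed by a space of dimension $G+1$. By the pigeonhole principle, a random $Z_0$ has exponentially many such partners $Z$.

The dimension $G+1$ cannot be exceeded by selecting somewhat fewer tests. Once more than $b-G$ point tests are selected, $v$ determines $u$. On the other hand, every point test beyond the $b$th costs one dimension, because $\deg u\le b+G$. So we have exponentially many optimal selections, and we are free to use the choice among them to store an assignment.

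We read the assignment from the values of $f=F_Z/F_{Z_0}$ at \emph{anchors} $A_1,\ldots,A_n$, one for each variable. A random map $\chi_i:\F_q\to\{0,1\}$ turns the value at $A_i$ into a bit. The family of available functions $f$ is so large that one of them matches a given satisfying assignment on almost all variables. For each clause, and each tuple of values $(c_i)$ whose bits satisfy it, we add the \emph{clause test}
\[
 (u/F_{Z_0})(A_i)=c_i\,v(A_i)\qquad\text{for each variable $i$ of the clause}.
\]
The space of multiples of $F_Z$ passes one such test for almost every clause, at no cost in dimension.

\subsection{Recovering an Assignment from a Subcode}

In the NO case we must still select this many tests. Making up the number with extra point tests loses dimension. The alternative is to select more clause tests than any assignment can satisfy. Many variables then receive two different values $c_i\ne c_i'$, and each such conflict forces $v(A_i)=0$. Since $v$ determines $u$, this loses dimension as well.

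\paragraph{The Role of the Curve.}
There are up to $q^3$ tests per clause, so a linear-size reduction needs $q$ to be constant. The line over $\F_q$ then has too few points, and we replace it by a curve with many rational points. Agreement of top coefficients becomes a congruence at a place at infinity. The number of divisor classes is small enough for the pigeonhole argument to survive.

\section{A Code with a Gap in Its Shortened Subcodes}\label{sec:code}

This section and the next two prove the following theorem.

\begin{theorem}[Hardness for Shortened Subcodes]\label{thm:code}
Fix $0<\delta<1$ and $B\ge1$. There are constants $a$, $C'$ and a rational $0<\eps<1$, and a randomized polynomial-time algorithm, with the following property. The input is a $3$CNF formula $\varphi$ with $m$ clauses, for $m$ sufficiently large, in which each variable occurs in at most $B$ clauses. The output is a block code $\cC\le(\F_2^a)^N$ with $m\le N\le C'm$, together with integers $1\le k\le N$ and $\eps N\le d\le aN$.
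\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\varphi$ is satisfiable, then with probability at least $19/20$ some set $S$ of size $k$ has $\dim\cC_S\ge d$.
\item If $\varphi$ is $\delta$-unsatisfiable, then for every choice of randomness, every set $S$ with $|S|\le k+\eps N$ has $\dim\cC_S\le d-\eps N$.
\end{enumerate}
\end{theorem}

We may assume that $\delta$ is rational and that every variable occurs in $\varphi$. The number $n$ of variables is then at most $3m$. For a clause $C$, let $I_C\subseteq[n]$ be its set of variables.

\paragraph{Parameters.}
Put $\zeta=\delta/1000$. Fix an even integer $\nu$ so large that $\ell=2^{\nu/2}$ satisfies
\begin{equation}\label{eq:field}
 \ell-2-20\nu\ge10\nu/\zeta,
\end{equation}
and let $q=\ell^2=2^\nu$. In particular $q\ge4/\zeta$. Let $s$ be the least power of $\ell$ with $s\ge q^3m$, and set
\begin{equation}\label{eq:params}
 G=3s,\qquad b=10\nu s,\qquad m'=\lceil(1-\delta/2)m\rceil,\qquad
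 \Delta=\left\lfloor\frac{\delta m}{8Bq^3}\right\rfloor .
\end{equation}
Thus $n\le s$ and $\Delta\le m\le s$.

Take the function field of Theorem~\ref{thm:tower}, of genus $g\le s$. Among its rational places fix one place $P_\infty$, a set $\cP$ of $2b$ further places, and a set $\cA$ of $(\ell-1-20\nu)s$ places disjoint from both. By~\eqref{eq:field},
\begin{equation}\label{eq:pool}
 \frac{b}{|\cA|-n}\le\zeta .
\end{equation}
Write $d_0=\dim L(GP_\infty)$. By (F1), $d_0=G+1-g>2s$.

\subsection{The Space and Its Tests}

The reduction makes three independent random choices.
\begin{itemize}
\item A uniformly random set $Z_0\subseteq\cP$ of size $b$.
\item A uniformly random sequence of distinct anchors $A_1,\ldots,A_n\in\cA$.
\item Independent uniformly random maps $\chi_1,\ldots,\chi_n:\F_q\to\{0,1\}$.
\end{itemize}
Define
\begin{equation}\label{eq:W}
 W=L(GP_\infty)\oplus L(Z_0-GP_\infty)\ \subseteq\ L(Z_0+GP_\infty).
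\end{equation}
The sum is direct because the two summands intersect in $L(-GP_\infty)=0$. For $u\in W$, write $v_u\in L(GP_\infty)$ for its first component. Both $u$ and $v_u$ are regular at every place of $\cA$.

Each test $j$ specifies a subspace $W_j\le W$. For each $P\in\cP$ there is a \emph{point test}, with
\[
 W_P=W\cap L(Z_0+GP_\infty-P).
\]
For each clause $C$, and each $c\in\F_q^{I_C}$ such that the bits $(\chi_i(c_i))_{i\in I_C}$ satisfy $C$, there is a \emph{clause test}, with
\[
 W_{(C,c)}=\{u\in W:\ u(A_i)=c_i\,v_u(A_i)\text{ for all }i\in I_C\}.
\]
We say that this test \emph{gives the value $c_i$} to variable $i$. Repeated clauses get separate tests. Every $W_j$ has codimension at most three in $W$.

Let $\cT$ be the set of all tests and $N=|\cT|$. There are at most $q^3m\le s$ clause tests, so
\begin{equation}\label{eq:N}
 m\le2b\le N\le(20\nu+1)s\le C'm,\qquad C'=(20\nu+1)\ell q^3 .
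\end{equation}
For $X\subseteq\cT$ write $W_X=\bigcap_{j\in X}W_j$.

\subsection{The Code}

For each test choose an $\F_q$-linear map $\psi_j:W\to\F_q^3$ with kernel $W_j$. Identify $\F_q^3$ with $\F_2^a$, where $a=3\nu$, and identify $\cT$ with $[N]$. The output is
\[
 \cC=\{(\psi_j(u))_{j\in\cT}:u\in W\},\qquad k=N-b-m',\qquad d=\nu d_0 .
\]
By Theorem~\ref{thm:tower} and linear algebra, we can compute a generator matrix in polynomial time.

A function passing all the point tests lies in $L(Z_0+GP_\infty-\cP)$. This space is zero, since the divisor has degree $G-b<0$. The map from $W$ to $\cC$ is therefore injective, and
\begin{equation}\label{eq:dictionary}
 \dim_{\F_2}\cC_S=\nu\cdot\dim_{\F_q}W_{\cT\setminus S}\qquad(S\subseteq\cT).
\end{equation}
Put $\eps=\delta/(16Bq^3C')$. For large $m$ we have $\Delta\ge\delta m/(16Bq^3)\ge\eps N$. The inequalities $1\le k\le N$ and $\eps N\le d\le aN$ follow from $N\ge2b$, $m'<b$ and $\Delta<d_0\le G+1$.

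\section{Finding an Assignment in a Divisor Class}\label{sec:completeness}

We prove part~(i) of Theorem~\ref{thm:code}. The first step is to find many functions whose zeros all lie in $\cP$.

\subsection{A Large Family of Functions}

Let $Z,Z'\subseteq\cP$ have size $b$. Write $Z\approx Z'$ if there is a function $f$ with $\operatorname{div}(f)=Z-Z'$ such that $f-1$ vanishes to order at least $2G$ at $P_\infty$. The functions satisfying this last condition form a multiplicative group, so $\approx$ is an equivalence relation.

For $Z\approx Z_0$ let $f_Z$ be the corresponding function, so that
\begin{equation}\label{eq:fZ}
 \operatorname{div}(f_Z)=Z-Z_0,\qquad f_Z-1\in L(Z_0-2GP_\infty).
\end{equation}
Let $\cF=\{f_Z:Z\approx Z_0\}$. Distinct sets give distinct functions. The reduction never computes $\cF$.

\begin{lemma}[A Popular Class]\label{lem:popular}
With probability at least $1-\zeta$ over $Z_0$, we have $|\cF|\ge4^n/\zeta$.
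\end{lemma}

\begin{proof}
We first count equivalence classes. In each linear equivalence class that contains a $b$-element subset of $\cP$, fix one such subset $Z^*$. For any subset $Z$ in that class there is a unique function with divisor $Z-Z^*$ and value $1$ at $P_\infty$. Its expansion at $P_\infty$ modulo the $2G$th power of a local parameter takes at most $q^{2G-1}$ values. Two sets with the same truncated expansion are equivalent, as we see by dividing their functions. By (F3), the number of classes of $\approx$ is at most
\[
 (\sqrt q+1)^{2g}\,q^{2G}\le q^{2s}q^{6s}=q^{8s}.
\]
Hence at most $q^{9s}$ sets lie in classes of size less than $q^s$. There are $\binom{2b}{b}\ge2^b=q^{10s}$ sets in all. So $|\cF|\ge q^s$ with probability at least $1-q^{-s}$. Since $q\ge4/\zeta$ and $s\ge n$, we have $q^{-s}\le\zeta$ and $q^s\ge4^n/\zeta$.
\end{proof}

\subsection{Matching the Values at the Anchors}

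\begin{lemma}[Matching an Assignment]\label{lem:matching}
Fix $\sigma\in\{0,1\}^n$, and fix $Z_0$ with $|\cF|\ge4^n/\zeta$. With probability at least $1-48\zeta/\delta$ over the anchors and the maps $\chi_i$, some $f\in\cF$ has the following property. For at least $m'$ clauses $C$, we have $\chi_i(f(A_i))=\sigma_i$ for all $i\in I_C$.
\end{lemma}

\begin{proof}
Reveal the pairs $(A_i,\chi_i)$ in order, and define families $\cF=\cF_0\supseteq\cF_1\supseteq\cdots\supseteq\cF_n$. Let $y_i$ be the fraction of functions $f\in\cF_{i-1}$ with $\chi_i(f(A_i))=\sigma_i$. If $y_i\ge1/4$, let $\cF_i$ consist of these functions. Otherwise call $i$ \emph{bad} and put $\cF_i=\cF_{i-1}$. In either case $|\cF_i|\ge|\cF|/4^i\ge1/\zeta$.

Condition on the first $i-1$ pairs. For $c\in\F_q$, let $\pi_c$ be the fraction of $f\in\cF_{i-1}$ with $f(A_i)=c$. Two distinct members of $\cF$ differ by a nonzero element of $L(Z_0)$, so by (F2) they agree on at most $b$ places of $\cA$. The anchor $A_i$ is uniform on at least $|\cA|-n$ places. By~\eqref{eq:pool},
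\[
 \mathbb E_{A_i}\sum_c\pi_c^2\le\frac1{|\cF_{i-1}|}+\frac{b}{|\cA|-n}\le2\zeta .
\]
Given $A_i$, the quantity $y_i$ is the sum of the $\pi_c$ multiplied by independent fair bits. It has mean $1/2$ and variance $\frac14\sum_c\pi_c^2$. Thus $\mathbb E(y_i-1/2)^2\le\zeta/2$, and $i$ is bad with probability at most $8\zeta$.

The expected number of clauses containing a bad variable is at most $24\zeta m$. By Markov's inequality, it exceeds $\delta m/2$ with probability at most $48\zeta/\delta$. Otherwise at least $m'$ clauses contain no bad variable, and any $f\in\cF_n$ has the required property.
\end{proof}

\subsection{The Subcode for a Satisfying Assignment}

\begin{proof}[Proof of Theorem~\ref{thm:code}(i)]
Let $\sigma$ satisfy $\varphi$. The conclusions of Lemmas~\ref{lem:popular} and~\ref{lem:matching} both hold with probability at least $1-\zeta-48\zeta/\delta\ge19/20$. Let $f=f_Z$ be the resulting function, and take $m'$ of the clauses on which it matches $\sigma$. For each such clause $C$, the pair $(C,(f(A_i))_{i\in I_C})$ is a clause test, because $\sigma$ satisfies $C$. Let $X$ consist of these $m'$ tests and the $b$ point tests in $Z$.

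Take any $v\in L(GP_\infty)$ and put $u=fv$. By~\eqref{eq:fZ},
\[
 u=v+(f-1)v,\qquad (f-1)v\in L(Z_0-GP_\infty).
\]
So $u\in W$ and $v_u=v$. Also $u\in L(Z_0+GP_\infty-Z)$, so $u$ passes the point tests in $X$. Finally $u(A_i)=f(A_i)v_u(A_i)$ for every $i$, so $u$ passes the clause tests in $X$. Hence $\dim W_X\ge d_0$. The set $S=\cT\setminus X$ has size $k$, and~\eqref{eq:dictionary} gives $\dim\cC_S\ge d$.
\end{proof}

\section{From a Large Subcode to a Global Assignment}\label{sec:soundness}

\begin{proposition}[Loss of Dimension]\label{prop:sound}
Suppose $\varphi$ is $\delta$-unsatisfiable. If $X\subseteq\cT$ and $|X|\ge b+m'-\Delta$, then $\dim W_X\le d_0-\Delta$.
\end{proposition}

\begin{proof}
Let $Z\subseteq\cP$ be the set of point tests in $X$. We will apply (F1) to divisors of degree $G-\Delta$. This degree is at least $2s>2g-1$, so their spaces have dimension exactly $d_0-\Delta$.

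\emph{Many Point Tests.}
Suppose $|Z|\ge b+\Delta$, and choose $Z'\subseteq Z$ of size $b+\Delta$. Then $W_X\subseteq L(Z_0+GP_\infty-Z')$. This divisor has degree $G-\Delta$, which proves the claim. From now on assume $|Z|<b+\Delta$.

\emph{The First Component Determines the Function.}
There are at most $s$ clause tests in all, so
\[
 |Z|\ge b-\Delta-s>b-G .
\]
If $u\in W_X$ and $v_u=0$, then
\[
 u\in L(Z_0-GP_\infty)\cap L(Z_0+GP_\infty-Z)=L(Z_0-GP_\infty-Z).
\]
The last divisor has negative degree, so $u=0$. Thus $u\mapsto v_u$ is injective on $W_X$.

\emph{Counting Conflicts.}
Call a variable \emph{conflicted} if two clause tests in $X$ give it different values, and let $h$ be the number of conflicted variables. If the tests in $X$ give variable $i$ exactly one value $c_i$, set $\sigma_i=\chi_i(c_i)$. Set the remaining bits of $\sigma$ arbitrarily.

A clause with no conflicted variable has at most one test in $X$, and if it has one then $\sigma$ satisfies it. These clauses therefore contribute at most $(1-\delta)m$ tests. At most $Bh$ clauses contain a conflicted variable, and each contributes at most $q^3$ tests. On the other hand, $X$ contains more than $m'-2\Delta$ clause tests because $|Z|<b+\Delta$. Hence
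\[
 Bq^3h>m'-2\Delta-(1-\delta)m\ge\frac{\delta m}2-2\Delta\ge\frac{\delta m}4 ,
\]
and so $h\ge\Delta$.

\emph{Each Conflict Costs a Dimension.}
Let $i$ be conflicted, with values $c\ne c'$. Every $u\in W_X$ satisfies $c\,v_u(A_i)=u(A_i)=c'v_u(A_i)$, so $v_u(A_i)=0$. Let $E$ be the set of anchors of $\Delta$ conflicted variables. Then $u\mapsto v_u$ embeds $W_X$ in $L(GP_\infty-E)$. This divisor also has degree $G-\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:code}(ii)]
If $|S|\le k+\eps N$, then $X=\cT\setminus S$ has size at least $b+m'-\Delta$. Proposition~\ref{prop:sound} and~\eqref{eq:dictionary} give $\dim\cC_S\le d-\nu\Delta\le d-\eps N$.
\end{proof}

\section{From the Code to a Lattice}\label{sec:lattice}

Fix the constants $a$ and $\eps$ of Theorem~\ref{thm:code}, and an output $(\cC,k,d)$. Call the output a \emph{YES instance} if some $S$ of size $k$ has $\dim\cC_S\ge d$. Call it a \emph{NO instance} if $\dim\cC_S\le d-\eps N$ whenever $|S|\le k+\eps N$.

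\paragraph{Parameters.}
Choose a positive integer $\kappa$ such that
\begin{equation}\label{eq:kappa}
 2^{\kappa\eps}\ge384w,\qquad\text{where}\quad w=\left\lceil\frac{4\kappa(a+1)}{\eps^2}\right\rceil .
\end{equation}
This is possible because $w$ grows only linearly with $\kappa$. Set
\begin{equation}\label{eq:lattice-params}
 J=\left\lceil\frac{w}{\ln2}\right\rceil,\qquad D=2w^2\,2^J,\qquad t_0=\frac w{2D},\qquad
 \eta=\frac1{w\lceil\log_2(1/t_0)\rceil}.
\end{equation}
All of these are constants, and $e^w\le2^J<2e^w$. The target length is $R=wk$. Since $k\le N$,
\begin{equation}\label{eq:eta}
 \eta R\le N,\qquad t_0^{-\eta R}\le2^N .
\end{equation}

\subsection{Applying a Hadamard Code to Each Block}

Let $\bH$ be the $D\times J$ binary matrix in which every vector of $\F_2^J$ appears as a row exactly $2w^2$ times. The \emph{syndrome} of $\bx\in\Z^D$ is $\bx\bH\bmod2$. For $|t|<1$, put
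\[
 \theta(t)=\sum_{z\in\Z}t^{|z|}=\frac{1+t}{1-t},\qquad \Phi(t)=\frac{\theta(t)^D-1}{2^J}.
\]

\begin{lemma}[Exact Equidistribution]\label{lem:equi}
For every $\mathbf c\in\F_2^J$ and $|t|<1$,
\[
 \sum_{\substack{\bx\in\Z^D\setminus\{0\}\\ \bx\bH\equiv\mathbf c}}t^{\|\bx\|_1}=\Phi(t).
\]
In particular, the integer vectors of any given positive $\ell_1$ norm are equally distributed among the $2^J$ syndromes.
\end{lemma}

\begin{proof}
Let $\mathbf y\in\F_2^J$ be nonzero. Exactly half of the rows of $\bH$ have inner product one with $\mathbf y$. Since $\theta(-t)=1/\theta(t)$,
\[
 \sum_{\bx\in\Z^D}(-1)^{\langle\bx\bH,\mathbf y\rangle}t^{\|\bx\|_1}=\theta(t)^{D/2}\theta(-t)^{D/2}=1 .
\]
The term $\bx=0$ contributes $1$, so the sum over nonzero $\bx$ vanishes. For $\mathbf y=0$, the sum over nonzero $\bx$ is $\theta(t)^D-1$. Fourier inversion on $\F_2^J$ gives the formula. Comparing coefficients of $t$ gives the last claim.
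\end{proof}

\begin{lemma}[Bounds for One Block]\label{lem:block}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $0<t\le t_0$, we have $\Phi(t)\le2\exp(2Dt-w)$.
\item Every syndrome is attained by at least $t_0^{-w}/(24w)$ vectors in $\{0,\pm1\}^D$ with exactly $w$ nonzero entries.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we have $\ln\theta(t)\le2t+t^3$ when $0<t\le1/2$, and $Dt_0^3=w^3/(8D^2)\le\ln2$. So $\theta(t)^D\le2e^{2Dt}$. Now use $2^J\ge e^w$.

For (ii), let $n_w$ be the number of vectors in $\Z^D$ of $\ell_1$ norm $w$. Of these, $n_w'=2^w\binom Dw$ lie in $\{0,\pm1\}^D$. Choosing absolute values and then signs gives $n_w\le2^w\binom{D+w-1}{w}$. Therefore
\[
 \frac{n_w'}{n_w}\ge\prod_{i=0}^{w-1}\frac{D-i}{D+i}\ge1-\frac{w^2}D=1-2^{-J-1}.
\]
By Lemma~\ref{lem:equi}, each syndrome is attained by $2^{-J}n_w$ vectors of norm $w$. At most $2^{-J-1}n_w$ of them lie outside $\{0,\pm1\}^D$, so at least $2^{-J-1}n_w$ lie inside. Finally,
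\[
 n_w\ge n_w'\ge\frac{(2D)^w}{2\,w!},\qquad 2^{-J-1}>\frac{e^{-w}}4,\qquad w!\le3w\left(\frac we\right)^w .
\]
Together these give $2^{-J-1}n_w\ge(2D/w)^w/(24w)$.
\end{proof}

\subsection{Counting the Short Vectors}

Let $\cC'\le(\F_2^J)^N$ be the block code obtained by writing $\kappa$ arbitrary codewords of $\cC$ side by side in each block and appending $J-\kappa a$ zeros. This is possible since $J\ge w\ge\kappa a$. For every $S$ we have $|\cC'_S|=|\cC_S|^\kappa$. Put $M=DN$ and define
\[
 \Lambda_0=\{(\bx_1,\ldots,\bx_N)\in(\Z^D)^N:\ (\bx_i\bH\bmod2)_{i\in[N]}\in\cC'\}.
\]
This lattice contains $2\Z^M$, so it has rank $M$. Set
\begin{equation}\label{eq:Y}
 Y=2^{\kappa d}\,t_0^{-R}\,(24w)^{-N}.
\end{equation}

\begin{proposition}[The Counting Gap]\label{prop:count}
We have $Y\ge2^N$, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On a YES instance, $\Lambda_0$ contains at least $Y$ vectors in $\{0,\pm1\}^M$ with exactly $R$ nonzero entries.
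\item On a NO instance, $\Lambda_0$ contains at most $2^{-N}Y$ vectors with $\|\bx\|_1\le(1+\eta)R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $U=2^{\kappa(d-\eps N)}t_0^{-R}8^N$. Since $d\ge\eps N$, we have $U\ge1$. By~\eqref{eq:kappa},
\begin{equation}\label{eq:ratio}
 \frac YU=\left(\frac{2^{\kappa\eps}}{192w}\right)^N\ge2^N .
\end{equation}
In particular $Y\ge2^N$.

For (i), take $S$ of size $k$ with $\dim\cC_S\ge d$. Choose one of the at least $2^{\kappa d}$ codewords of $\cC'_S$. In each block of $S$, choose a vector from Lemma~\ref{lem:block}(ii) with the prescribed syndrome, and put zero in the other blocks. This produces at least
\[
 2^{\kappa d}\left(\frac{t_0^{-w}}{24w}\right)^k\ge Y
\]
distinct lattice vectors, each with exactly $wk=R$ nonzero entries.

For (ii), put $R'=(1+\eta)R$. Let $n(S)$ count the vectors of $\Lambda_0$ with $\ell_1$ norm at most $R'$ whose set of nonzero blocks is exactly $S$. The syndromes of such a vector form a codeword of $\cC'_S$. By Lemma~\ref{lem:equi}, for every $0<t<1$,
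\begin{equation}\label{eq:chernoff}
 n(S)\le t^{-R'}\,|\cC_S|^\kappa\,\Phi(t)^{|S|}.
\end{equation}
We claim that every $S$ satisfies
\begin{equation}\label{eq:each-S}
 n(S)\le2^{\kappa(d-\eps N)}\,t_0^{-R'}\,2^N .
\end{equation}

\emph{Case 1. The Support Is Small.}
Suppose $|S|\le k+\eps N$, and take $t=t_0$ in~\eqref{eq:chernoff}. Lemma~\ref{lem:block}(i) gives $\Phi(t_0)\le2$. Since this is a NO instance, $|\cC_S|\le2^{d-\eps N}$. This proves~\eqref{eq:each-S}.

\emph{Case 2. The Support Is Large.}
Suppose $|S|>k+\eps N$, and take $t=t_0e^{-\eps}$. Since $1-e^{-\eps}\ge\eps-\eps^2/2$, Lemma~\ref{lem:block}(i) gives $\Phi(t)\le2\exp(-w(\eps-\eps^2/2))$. Using the trivial bound $|\cC_S|\le2^{aN}$, we get
\[
 n(S)\le2^{\kappa aN}\,t_0^{-R'}\,2^N\exp\bigl(\eps R'-w(\eps-\eps^2/2)|S|\bigr).
\]
By~\eqref{eq:eta}, $\eps R'\le\eps wk+N$. The argument of the exponential is therefore at most
\[
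 N-w\eps(|S|-k)+\frac{w\eps^2N}2\ \le\ N-\frac{w\eps^2N}2\ \le\ N-2\kappa(a+1)N\ \le\ -\kappa aN .
\]
Thus $n(S)\le t_0^{-R'}2^N$, which proves~\eqref{eq:each-S} because $d\ge\eps N$.

Now sum~\eqref{eq:each-S} over the $2^N$ sets $S$, and use $t_0^{-R'}\le2^Nt_0^{-R}$ from~\eqref{eq:eta}. The total is at most $U$, and $U\le2^{-N}Y$ by~\eqref{eq:ratio}.
\end{proof}

\subsection{Passing to a Random Sublattice}

Let $Q$ be the least prime greater than $(1+\eta)R$. It is odd, and $Q=O(N)$ by Bertrand's postulate. Let $K$ be the least integer with $Q^K\ge2^{-\lfloor N/2\rfloor}Y$. Since $Y\ge2^N$, we have $K\ge1$ and
\begin{equation}\label{eq:K}
 2^{-\lfloor N/2\rfloor}Y\le Q^K<Q\cdot2^{-\lfloor N/2\rfloor}Y .
\end{equation}
Choose a uniformly random matrix $\mathbf V\in\F_Q^{M\times K}$. The output lattice is
\[
 \Lambda=\{\bx\in\Lambda_0:\ \bx\mathbf V\equiv0\pmod Q\}.
\]

\begin{lemma}[The Gap in Length]\label{lem:sparsify}
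Each of the following holds with probability $1-2^{-\Omega(N)}$ over $\mathbf V$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On a YES instance, $\Lambda$ contains a vector in $\{0,\pm1\}^M$ with exactly $R$ nonzero entries.
\item On a NO instance, every nonzero $\bx\in\Lambda$ has $\|\bx\|_1>(1+\eta)R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take the vectors of Proposition~\ref{prop:count}(i) and keep one from each pair $\pm\bx$. At least $Y/2$ remain. Two nonzero vectors in $\{0,\pm1\}^M$ are proportional modulo $Q$ only if they agree up to sign. So the events $\bx\in\Lambda$ for the remaining vectors are pairwise independent, each with probability $Q^{-K}$. By Chebyshev's inequality and~\eqref{eq:K}, the probability that none occurs is at most
\[
 2Q^K/Y<2Q\cdot2^{-\lfloor N/2\rfloor}.
\]

For (ii), a nonzero integer vector with $\ell_1$ norm at most $(1+\eta)R<Q$ is nonzero modulo $Q$. If it lies in $\Lambda_0$, it therefore lies in $\Lambda$ with probability $Q^{-K}$. By Proposition~\ref{prop:count}(ii) and~\eqref{eq:K}, the expected number of such vectors in $\Lambda$ is at most $2^{-N}YQ^{-K}\le2^{-N/2}$.
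\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\paragraph{The Reduction.}
Fix $\delta>0$. Apply Theorem~\ref{thm:pcp}(ii) to bound the number of occurrences of each variable. Then apply Theorem~\ref{thm:code} with the resulting constants $\delta'$ and $B$, followed by the construction of Section~\ref{sec:lattice}. The rank is $M=DN=O(m)$.

A satisfiable formula gives a YES instance with probability at least $19/20$, and a $\delta$-unsatisfiable formula always gives a NO instance. By Lemma~\ref{lem:sparsify}, the total error is at most $1/20+2^{-\Omega(m)}$, which is below $1/10$ for large $m$. We decide formulas of bounded size by exhaustive search, and output $R=1$ with $\Lambda=\Z$ or $\Lambda=2\Z$. This is correct because $\eta<1$.

\paragraph{Encoding the Output in Polynomial Time.}
The number $Y$ is rational with $O(N)$ bits, so we can compute $Q$ and $K=O(N)$ exactly. The lattice $\Lambda$ is the set of integer solutions of $O(N)$ linear congruences modulo $2$ and modulo $Q$. It contains $2Q\Z^M$ and hence has rank $M$. A Hermite normal form computation~\cite{KB} gives a basis in polynomial time. The random choices can be sampled from fair bits with exponentially small additional error. This proves Theorem~\ref{thm:main}.\qed

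\paragraph{Passing to the $\ell_p$ Norm.}
Take the absolute constant $\delta$ from Theorem~\ref{thm:pcp}(i) and the corresponding $\eta$ from Theorem~\ref{thm:main}. Fix a rational $p\ge1$ and a rational $\gamma$ with $1<\gamma<(1+\eta)^{1/p}$. Given $R$, binary search with integer powers finds a rational $r$ such that
\[
 R^{1/p}\le r\le\frac{((1+\eta)R)^{1/p}}{\gamma}.
\]
In case~(i) of Theorem~\ref{thm:main}, we have $\lambda_1^{(p)}(\Lambda)\le R^{1/p}\le r$. In case~(ii), every nonzero $\bx\in\Lambda$ has
\[
 \|\bx\|_p^p\ge\|\bx\|_1>(1+\eta)R\ge(\gamma r)^p .
\]
Composing with Theorem~\ref{thm:pcp}(i) proves Corollary~\ref{cor:main}(i).

For part~(ii), suppose $\gamma$-$\GapSVP_p$ has an algorithm running in time $2^{O(M^{1-\eps})}$ times a polynomial, where $0<\eps<1$. Reduce its error by repetition and run it on the output of the reduction. Since $M=m(\log m)^{O(1)}$, this decides $\SAT$ with bounded error in time $2^{O(m^{1-\eps/2})}$.\qed

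\end{document}
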